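# The classical multidimensional continued fractions are not strongly convergent in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Jacobi–Perron, Brun and Selmer algorithms have positive second Lyapunov exponent in every sufficiently large dimension, and that the triangle map does in every dimension $d\ge4$. Their approximation errors $|p-q\alpha|$ therefore grow exponentially for almost every $\alpha$. This disproves the conjecture that the classical algorithms are strongly convergent in all dimensions, and confirms a prediction of Berthé, Steiner and Thuswaldner. We also show that Lagrange's periodicity theorem fails for the triangle map in every totally real field of degree at least four.

## 1. Introduction

Ordinary continued fractions have two properties that a multidimensional version should reproduce. The errors $|p_k-q_k\alpha|$ tend to zero, and periodicity characterizes quadratic irrationals. Generalizing the second property is Hermite's problem, which motivated the triangle map [Ga, A+]. We prove negative results about both properties.

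### The algorithms

Let $d\ge2$ and $n=d+1$, and let $|\cdot|$ be the maximum norm. Each algorithm is a map $T$, defined almost everywhere on a cone $\Omega\subset\mathbb R^n_{>0}$.

* **Jacobi–Perron.** $\Omega=\{x_i<x_n\text{ for }i<n\}$, and $Tx=(x_2-a_2x_1,\dots,x_n-a_nx_1,x_1)$ with $a_i=\lfloor x_i/x_1\rfloor$.
* **Brun.** $\Omega=\{x_1>\dots>x_n\}$. Replace $x_1$ by $x_1-x_2$ and sort.
* **Selmer.** $\Omega=\{x_1>\dots>x_n,\ x_{n-1}+x_n>x_1\}$, the usual absorbing set. Replace $x_1$ by $x_1-x_n$ and sort.
* **Triangle map** [GL]. $\Omega=\{x_1>\dots>x_n\}$, and $Tx=(x_2,\dots,x_n,x_1-x_2-ax_n)$ with $a=\lfloor (x_1-x_2)/x_n\rfloor$.

Write $x=A(x)Tx$, where $A(x)\in GL_n(\mathbb Z)$ is the nonnegative matrix of the step. Put $x^{(k)}=T^kx$ and $M_k=A(x^{(0)})\cdots A(x^{(k-1)})$. The columns $W$ of $M_k$ are the *convergents*. If $x_j$ is the largest coordinate of $x$, their error is
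$$\Delta_k(x)=\max_W\,|W-W_j\,x/x_j|.$$
The algorithm is *strongly convergent* at $x$ if $\Delta_k(x)\to0$.

We use the following known fact. On the rays of $\Omega$, each map has an ergodic invariant probability $\mu$ equivalent to Lebesgue measure, and $\log\|A\|$ is $\mu$-integrable. See [Sc, La] for the first three maps. For the triangle map see [GL]; integrability follows from the density recalled in Section 4. Thus the Lyapunov exponents $\lambda_1\ge\lambda_2$ are defined, for almost every $x$, by
$$\tfrac1k\log\|M_k\|\to\lambda_1,\qquad \tfrac1k\log\|\wedge^2M_k\|\to\lambda_1+\lambda_2 .$$
Put $\eta=1-\lambda_2/\lambda_1$. Under Lagarias's standard hypotheses, this is the almost sure exponent in the approximation $|\alpha-p/q|\le q^{-\eta+o(1)}$ by convergents [La, Theorem 4.1].

### Previous results

For Jacobi–Perron, Broise-Alamichel and Guivarc'h [BG] proved that the Lyapunov spectrum is simple for all $d$, and that $\lambda_2<0$ for $d=2$. For Brun, almost everywhere strong convergence is known for $d=2$ [FIKO] and, with computer assistance, for $d=3$ [Ha]. For Selmer, $\lambda_2<0$ is known for $d=2$ [Na] and, with computer assistance, for $d=3$ [BST].

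It was conjectured that $\lambda_2<0$ in every dimension; see [La, Ha] and the account in [BST, §§1, 3]. Berthé, Steiner and Thuswaldner [BST] found numerical evidence to the contrary and predicted that the classical algorithms all lose strong convergence in high dimension. To my knowledge, $\lambda_2>0$ had not been proved for any of the four maps in any dimension.

Concerning periodicity, an eventually periodic triangle sequence forces algebraicity in every dimension [GL]. Karpenkov [K1, K2] obtained periodicity for all cubic vectors using algorithms that also read the conjugate vectors. Non-periodicity of particular algebraic vectors under Jacobi–Perron has long been suspected but is unproved [K1].

### New results

**Theorem A.**

1. For Jacobi–Perron and every $d\ge2\cdot10^5$, we have $\lambda_2\ge(10^6+30\log n)^{-1}$.
2. For Brun, $\limsup_{d\to\infty}\eta\le 1/2$.
3. For Selmer, $\eta=O((\log d)^2/d)$.
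4. For the triangle map, $\lambda_2>0$ for every $d\ge4$, and $\eta=O((\log d)/d)$.

In particular, for all large $d$, each algorithm has $\lambda_2>0$, and $\Delta_k(x)\to\infty$ exponentially fast for almost every $x$.

The last assertion follows from $\|\wedge^2M_k\|\le C_n\|M_k\|\Delta_k$, obtained by writing each column as a multiple of $x$ plus its error. It also covers the multiplicative Brun algorithm (the $d$-dimensional Gauss map), whose convergent matrices form a subsequence of Brun's.

**Theorem B.** Let $K\subset\mathbb R$ be a totally real field of degree $n\ge4$. The $\mathbb Q$-bases of $K$ whose triangle sequence is infinite and not eventually periodic are dense in $\Omega$. For example, $(\xi^3,\xi^2,\xi,1)$ is such a basis of $\mathbb Q(\xi)$ for $\xi=\sqrt2+\sqrt3-1$.

No computer calculation is used. I do not determine the exact dimensions at which $\lambda_2$ changes sign; the simulations in [BST] suggest that they are small. Theorem B leaves the cubic case open. For $d>2$, the triangle map of [GL] differs from the variant simulated in [BST].

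The idea behind Theorem A is that a random point, conditioned on its first $k$ digits, is uniformly distributed on a convex body. It is therefore unlikely to be unusually close to any convergent already computed. This limits the cancellation that normally obstructs lower bounds for Lyapunov exponents.

## 2. Random cylinders

**Lemma 1.** Let $Z$ be a real random variable with standard deviation $\sigma$.

(a) If its density is at most $h$, then $\sigma^2\ge1/(12h^2)$, and for all $c\in\mathbb R$ and $t>0$,
$$\mathbb P(|Z-c|\le t)\le2ht,\qquad \mathbb E\log|Z-c|\ge-\log(2eh).$$

(b) If its density is log-concave, then the density is at most $1/\sigma$.

In (a), the extremal distribution is uniform on an interval of length $1/h$. Part (b) is standard [LV, Lemma 5.5].

Choose a possibly random vector $q>0$ with $q_1=1$. Given $q$, choose $x\in\Omega$ with density proportional to $e^{-q\cdot x}$. Then $S=q\cdot x$ has the Gamma distribution of shape $n$, and is independent of $q$ and of the ray of $x$. In particular $\mathbb ES=n$ and $\mathbb E\log S=\psi(n)>\log(n-1)$, where $\psi$ is the digamma function.

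Let $\mathcal F_k$ be generated by $q$ and the first $k$ step matrices. Define
$$\varphi(v)=\frac{v_1}{q\cdot v},\qquad \theta=\varphi(x)\in(0,1),\qquad \sigma_k^2=\operatorname{Var}(\theta\mid\mathcal F_k).$$
A *cylinder* is the set of points with given first $k$ step matrices. It is a convex cone, since it is defined by linear inequalities. Given $\mathcal F_k$, the point $x/S$ is uniform on a hyperplane section of its cylinder, and $\theta$ is its first coordinate. Marginals of uniform measures on convex bodies are log-concave. Hence
$$\text{given }\mathcal F_k,\text{ the density of }\theta\text{ is at most }1/\sigma_k. \tag{1}$$
Let $w$ be the conditional probability, given $\mathcal F_k$, of the cylinder reached at time $k+N$. The density of $\theta$ given $\mathcal F_{k+N}$ is at most $1/(w\sigma_k)$, so
$$\sigma_{k+N}\ge w\,\sigma_k/\sqrt{12}. \tag{2}$$

**Lemma 2.**

(a) $\lambda_1=\int\log(|x|/|Tx|)\,d\mu$.

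(b) $\liminf_k \frac1k\mathbb E\log(1/\sigma_k)\ge\lambda_1-\lambda_2$.

(c) If $\mathbb E\log^+(\sigma_k/\sigma_{k+N})\le B$ for all $k$, then $\lambda_1-\lambda_2\le B/N$.

*Proof.* Put $r_k=|x^{(k)}|/|x|$. By Birkhoff's theorem, $\frac1k\log(1/r_k)$ tends to the integral in (a). By recurrence, $\min_i x^{(k)}_i/|x^{(k)}|$ is almost surely bounded below along a subsequence. Along it, $1/r_k$ is comparable to $\|M_k\|$, because $M_k\ge0$. This proves (a), and shows that $r_k=e^{-\lambda_1k+o(k)}$ almost surely.

Let $\tilde x$ be a conditionally independent copy of $x$ given $\mathcal F_k$. Then
$$|\theta-\tilde\theta|\le C_q\frac{|x\wedge\tilde x|}{|x||\tilde x|}\le C_q\|\wedge^2M_k\|\,r_k\tilde r_k .$$
Let $m_k$ be a conditional median of $r_k$. With conditional probability at least $1/4$, both $r_k$ and $\tilde r_k$ are at most $m_k$. So (1) gives $\sigma_k\le8C_q\|\wedge^2M_k\|m_k^2$. Also $\mathbb P(m_k\ge t)\le2\mathbb P(r_k\ge t)$. Consequently, for every $\varepsilon>0$,
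$$\mathbb P\big(\log(1/\sigma_k)\ge(\lambda_1-\lambda_2-\varepsilon)k\big)\to1 .$$
Since $\sigma_k\le1$, this gives (b). For (c), the nonnegative variable $\sum_{j<m}\log^+(\sigma_{jN}/\sigma_{(j+1)N})$ has mean at most $mB$ and is at least $\log(\sigma_0/\sigma_{mN})$. Let $m\to\infty$. ∎

## 3. The Jacobi–Perron algorithm

Take $q=(1,\dots,1)$. Each step deletes the first column of $M_k$ and appends a new one, so we may label the columns $W_{k-d},\dots,W_k$. Put
$$Q_k=q\cdot W_k,\qquad u_k=x_n^{(k)},$$
and let $b_k\ge1$ be the digit $a_n$ of the step from time $k-1$ to time $k$. That step divides by $u_k$, and $b_k$ is its largest digit. Thus
$$b_ku_k\le u_{k-1},\qquad b_kQ_{k-1}\le Q_k\le nb_kQ_{k-1},\qquad S=\sum_{m=0}^dQ_{k-m}\,x^{(k)}_{n-m}. \tag{3}$$

We will show that $s_k=\mathbb E\log(Q_k\sigma_k)$ grows linearly. The reason is that the errors of $N$ earlier convergents contribute separately to $\sigma_k^2$. This gains a factor $\sqrt N$, while all losses are absolute constants.

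**Lemma 3.** Given $\mathcal F_k$, the vector $y=x^{(k)}$ has density proportional to $\exp(-\sum_mQ_{k-m}y_{n-m})$ on a cone
$$\{y>0:\ y_i<y_{\pi(i)}\text{ for }i<n\},\qquad\text{where } i<\pi(i)\le n.$$
Moreover, $\mathbb E[1/b_{k+1}\mid\mathcal F_k]\le2/3$.

*Proof.* The formula for the density follows from (3) and $|\det M_k|=1$. We prove the description of the cone by induction, starting with $\pi\equiv n$.

Fix the next digits and write $y_i=a_iy_1+\rho_i$ with $0<\rho_i<y_1$. The constraint $y_1<y_{\pi(1)}$ only restricts the digits. For $1<i<n$, the constraint $y_i<y_{\pi(i)}$ is automatic if $a_i<a_{\pi(i)}$, and becomes $\rho_i<\rho_{\pi(i)}$ if $a_i=a_{\pi(i)}$. Put $\pi'(i-1)=\pi(i)-1$ in the latter case, and $\pi'(i-1)=n$ in all other cases, including $i=n$. This describes the cone of the next vector $(\rho_2,\dots,\rho_n,y_1)$.

Since $1$ is not a value of $\pi$, the conditional density of $y_1$ given the other coordinates is decreasing on $(0,y_{\pi(1)})\subset(0,y_n)$. So $y_1/y_n$ is stochastically smaller than a uniform variable on $(0,1)$. Hence
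$$\mathbb E[1/b_{k+1}\mid\mathcal F_k]\le\sum_{j\ge1}\frac1{j^2(j+1)}=\zeta(2)-1<\frac23.\qquad∎$$

It follows that
$$\mathbb E\,(b_{k-m+1}\cdots b_k)^{-1}\le(2/3)^m\qquad(0\le m\le k). \tag{4}$$
By (3), $S\le Q_ku_k\sum_mQ_{k-m}/Q_k$. For $k\ge d$ the last sum has mean at most $3$, so Jensen's inequality gives
$$\mathbb E\log(Q_ku_k)\ge\log\frac{n-1}{3}. \tag{5}$$

We next check integrability. Given $\mathcal F_k$, the point $\alpha=(y_i/y_n)_{i\le d}$ has density proportional to $(Q_k+\sum_{m\ge1}Q_{k-m}\alpha_{n-m})^{-n}$. This function varies by a factor of at most $n^n$, and its domain contains $\{0<\alpha_1<\dots<\alpha_d<1\}$. Thus $\mathbb P(b_{k+1}\ge t)\le n^nd!/t$, and the cylinder has probability at least $c_nQ_k^{-n}$.

By (3), the variables $\frac1k\log Q_k$ are therefore bounded in $L^2$. They tend to $\lambda_1$ almost surely, hence in mean. By (2) and (3), $\log\sigma_k$ and $\log u_k$ are integrable. Lemma 2(b) now gives
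$$\limsup_k s_k/k\le\lambda_2. \tag{6}$$

Let $h_{k,m}$ be the supremum of the conditional density of $x^{(k)}_{n-m}$, given $\mathcal F_k$ and all other coordinates of $x^{(k)}$. This law is an exponential law of rate $Q_{k-m}$ restricted to an interval, so $h_{k,m}\ge Q_{k-m}$. The next lemma says that a coordinate of age $m\ge5\log n$ is still spread out at scale $u_k$.

**Lemma 4.** If $5\log n\le m\le d\le k$, then $\mathbb E[u_kh_{k,m}]\le4$.

*Proof.* Put $j=k-m$, and let $\mathcal G$ be generated by $\mathcal F_j$ and $x_1^{(j)},\dots,x_{n-1}^{(j)}$. By Lemma 3, given $\mathcal G$, the coordinate $t=x_n^{(j)}$ has density $f(t)=Q_je^{-Q_j(t-t_0)}$ on a half-line $(t_0,\infty)$.

During the next $m\le d$ steps, this coordinate is never used as a divisor. So the divisors $u_{j+1},\dots,u_k$, all other coordinates, and their digits are $\mathcal G$-measurable. The variable $t$ is simply reduced modulo $u_{j+1},\dots,u_k$ in succession.

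Its first $l$ quotients partition $(t_0,\infty)$ into intervals $I$. Let $t_I$ denote the left endpoints, and put $H_l=\sum_If(t_I)$. Conditioning on $\mathcal F_k$ and the other coordinates at time $k$ amounts to conditioning on $\mathcal G$ and the level-$m$ interval containing $t$. On that interval, $h_{k,m}=f(t_I)/\int_If$. Therefore $\mathbb E[h_{k,m}\mid\mathcal G]=H_m$.

To pass from level $l-1$ to level $l$, each interval $I$ is cut at points spaced $u=u_{j+l}$ apart. Unless $I$ is the leftmost interval, the current remainder vanishes at $t_I$, so the new points are $t_I+u,t_I+2u,\dots$. Since $f$ decreases, they add at most $u^{-1}\int_If$ to the sum. In the leftmost interval the same bound holds after omitting the first new point, which adds at most $Q_j$. Thus
$$H_0=Q_j,\qquad H_l\le H_{l-1}+Q_j+1/u_{j+l}.$$
Now $Q_ju_j\le S$, and $S$ is independent of the digits. By (3) and (4),
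$$\mathbb E[u_kh_{k,m}]\le(m+1)\mathbb E[Q_ju_k]+\sum_{l=1}^m\mathbb E\frac{u_k}{u_{j+l}}\le n^2(2/3)^m+3\le4.\qquad∎$$

Let $D_j=Q_j(\varphi(W_j)-\theta)$ be the error of $W_j$, and put $v_{k,m}=\mathbb E[h_{k,m}^{-2}\mid\mathcal F_k]$.

**Lemma 5.** For $n\ge25$,
$$\sum_{m=0}^dv_{k,m}\,\mathbb E[D_{k-m}^2\mid\mathcal F_k]\le25n^2\sigma_k^2 .$$

*Proof.* Work conditionally on $\mathcal F_k$. Let $\bar\theta$ be the mean of $\theta$, and put $c_m=Q_{k-m}(\varphi(W_{k-m})-\bar\theta)$. The variable
$$S(\theta-\bar\theta)=\sum_mc_m\,x^{(k)}_{n-m}$$
has variance $n(n+1)\sigma_k^2$.

The constraints in Lemma 3 form a tree. Colour its vertices by the parity of their depth. Given the coordinates of one colour, those of the other colour are independent, with variances at least $1/(12h_{k,m}^2)$ by Lemma 1. Apply the law of total variance once for each colour, and add. This gives
$$\sum_mc_m^2v_{k,m}\le24n(n+1)\sigma_k^2 .$$
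Finally, $\mathbb E[D_{k-m}^2\mid\mathcal F_k]=c_m^2+Q_{k-m}^2\sigma_k^2$ and $Q_{k-m}^2v_{k,m}\le1$. So the sum in the statement is at most $(24n^2+25n)\sigma_k^2$. ∎

**Proof of Theorem A(1).** Let $L=\lceil5\log n\rceil$, $N=150000$ and $J=\{L,\dots,L+N-1\}$. For $d\ge2\cdot10^5$ we have $J\subset[1,d]$.

Fix $k\ge d$ and keep only the terms $m\in J$ in Lemma 5. The arithmetic–geometric mean inequality and Jensen's inequality give
$$\mathbb E\log\sigma_k\ge\log\frac{\sqrt N}{5n}+\frac1N\sum_{m\in J}\big(\mathbb E\log|D_{k-m}|-\mathbb E\log h_{k,m}\big).$$
Since $W_j$ is $\mathcal F_j$-measurable, (1) and Lemma 1 give $\mathbb E\log|D_j|\ge s_j-\log(2e)$. Lemma 4 gives $-\mathbb E\log h_{k,m}\ge\mathbb E\log u_k-\log4$. Adding $\mathbb E\log Q_k$ and using (5), we obtain
$$s_k\ge\frac1N\sum_{m\in J}s_{k-m}+\log\frac{\sqrt N\,(n-1)}{120\,e\,n}\ge\frac1N\sum_{m\in J}s_{k-m}+\frac16 .$$
By induction, $s_k\ge k/(6(L+N))-C_d$ for all $k$. Now (6) gives $\lambda_2\ge1/(6(L+N))$, which implies the stated bound. ∎

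## 4. Simplicial cylinders and the triangle map

For the other three algorithms, $\Omega$ is a simplicial cone and every branch maps onto $\Omega$. The cylinder at time $k$ is therefore $M_k\Omega$. Call its generators $V_1^{(k)},\dots,V_n^{(k)}$ its *vertices*, and put $P_i^{(k)}=\varphi(V_i^{(k)})$.

Write $x=\sum g_iV_i^{(k)}$. Given $\mathcal F_k$, the variables $Z_i=g_i\,q\cdot V_i^{(k)}$ are independent standard exponentials. We have $S=\sum Z_i$ and $S\theta=\sum Z_iP_i^{(k)}$. The variance formula for the uniform law on a simplex gives $\sum_i(P_i^{(k)}-\bar\theta)^2=n(n+1)\sigma_k^2$, where $\bar\theta=\mathbb E[\theta\mid\mathcal F_k]$. Hence
$$\mathbb E\Big[\sum_i(P_i^{(k)}-\theta)^2\Bigm|\mathcal F_k\Big]=n(n+2)\sigma_k^2. \tag{7}$$

**Proof of Theorem A(4).** Take $q=(1,\dots,1)$ and $V_i^{(k)}=M_k(e_1+\dots+e_i)$. As in [A+, GL], a step with digit $a$ replaces the vertices by
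$$(V_2,\dots,V_{n-1},\ V_n+aV_1,\ V_n+(a+1)V_1).$$
In particular $V_1^{(k+d-1)}=V_d^{(k)}$.

Condition on $\mathcal F_k$, and let $R=\max_iP_i-\min_iP_i$. We have $S(\theta-P_j)=\sum_iZ_i(P_i-P_j)$.

For $j=1$, the absolute value of this sum is at most $R(Z_2+\dots+Z_n)$. Its expected logarithm is therefore at most $\log R+\psi(d)$.

For $j=d$, the terms with the largest and smallest $P_i$ add up to $cZ-c'Z'$, where $c,c'\ge0$ and $c+c'=R$. This variable has density at most $1/R$, and adding the other independent terms preserves that bound. So the expected logarithm of the absolute value is at least $\log R-\log(2e)$.

Thus $f_k=\mathbb E\log|\theta-P_1^{(k)}|$ satisfies
$$f_{k+d-1}\ge f_k-\log(2e)-\psi(d).$$
Here $f_0$ is finite, and (7) gives $f_k\le\log(n+1)+\mathbb E\log\sigma_k$. By Lemma 2(b),
$$\lambda_1-\lambda_2\le\frac{\log(2e)+\psi(d)}{d-1}. \tag{8}$$

On $x_1=1$, the invariant density is proportional to $1/(x_2\cdots x_{n-1}(1+x_n))$ [GL]. In the coordinates $r_i=x_{i+1}/x_i$ it becomes $1/(1+r_1\cdots r_d)$ on $(0,1)^d$. This decreases in $r_1$, so $\lambda_1=\int\log(1/r_1)\,d\mu\ge1$.

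Hence the right side of (8) also bounds $\eta$. It is less than $1$ for all $d\ge4$, because $\log(2e)+\psi(4)<2.95$ and $\psi(d+1)-\psi(d)=1/d$. ∎

## 5. The Brun and Selmer algorithms

### 5.1. Two common tools

We use the natural extension of Arnoux and Nogueira [AN]. Suppose that
$$(x,q)\mapsto(A(x)^{-1}x,\ A(x)^{\mathsf T}q)$$
is, up to null sets, a bijection of $\Omega\times\Omega^*$ for some cone $\Omega^*$. This map preserves $e^{-q\cdot x}dx\,dq$. It commutes with the scalings $(x,q)\mapsto(cx,q/c)$, which preserve the same measure. It therefore preserves the quotient measure, which has density $e^{-q\cdot x}$ on either of the sections $q_1=1$ and $x_1=1$.

In both cases below the quotient measure is finite. We normalize it and sample $(x,q)$ on the section $q_1=1$. This is an instance of the model of Section 2. The sequence $(x^{(k)},M_k^{\mathsf T}q)$ is then stationary modulo scaling, and the ray of $x$ has law $\mu$.

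**Lemma 6.** Consider Brun's or Selmer's algorithm. Let $G$ be an event and $0<\rho\le n$. Suppose that for all $\varepsilon\in(0,1)$,
$$\mathbb P\Big(G\cap\Big\{\sum_i(P_i^{(k+N)}-\theta)^2<\rho\,\varepsilon^4\sigma_k^2\Big\}\Big)\le C_1\varepsilon .$$
Then, with $C_2$ depending only on $C_1$,
$$\mathbb E\log^+\frac{\sigma_k}{\sigma_{k+N}}\le\log\frac n{\sqrt\rho}+\mathbb P(G^c)\,N\log n+C_2 .$$

*Proof.* By (7) and Markov's inequality, the sum is at most $n(n+2)\sigma_{k+N}^2/\varepsilon$ outside an event of probability $\varepsilon$. So on $G$, outside an event of probability $(C_1+1)\varepsilon$,
$$\log\frac{\sigma_k}{\sigma_{k+N}}\le\frac12\log\frac{n(n+2)}\rho+\frac52\log\frac1\varepsilon .$$
Integrating this tail bound handles $G$.

On $G^c$ use (2). There are at most $n^N$ continuations of length $N$, so $\mathbb P(w<n^{-N}e^{-t})\le e^{-t}$. Hence $\mathbb E[\log(1/w);G^c]\le\mathbb P(G^c)N\log n+1$. ∎

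### 5.2. Proof of Theorem A(2)

We show that a positive proportion of the vertices survive for almost $n$ steps, while $\lambda_1\ge(1-o(1))(\log n)/n$.

**The stationary law.** Take $\Omega^*=\{q>0:q_1>q_i\text{ for }i\ge3\}$. The dual map replaces $q_2$ by $q_1+q_2$ and permutes the coordinates in the same way as those of $x$. Let $j$ be the position of $x_1-x_2$ after sorting.

For $j=1$, the image of $\Omega^*$ is $\Omega^*\cap\{q_2>q_1\}$. For $j\ge2$, it is the set where $q_1$ is largest and $q_j$ is second largest. These images partition $\Omega^*$, as required.

Put $\gamma(z)=(1-e^{-z})/z$ and $I(s)=\int_0^s\gamma$. Note that $1/(1+z)\le\gamma(z)\le\min(1,1/z)$. Integrating out $q_2,\dots,q_n$ on the section $q_1=1$ shows that $x$ has density proportional to
$$e^{-x_1}x_2^{-1}\prod_{i\ge3}\gamma(x_i).$$
Consequently:

* $z=x_1-x_2$ is a standard exponential, independent of $(x_2,\dots,x_n)$;
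* $s=x_2$ has density proportional to $e^{-s}I(s)^{n-2}/s$, which is integrable;
* given $s$, the numbers $x_3,\dots,x_n$ are an ordered independent sample from the density $\gamma/I(s)$ on $(0,s)$.

We have $I(s)\le s$ and $I(2\sqrt n)/I(\sqrt n)\ge1+c/\log n$. Comparing the intervals $(0,\sqrt n)$ and $(2\sqrt n,3\sqrt n)$ gives
$$\mathbb P(s<\sqrt n)\le\frac{I(\sqrt n)^{n-3}}{e^{-3\sqrt n}I(2\sqrt n)^{n-2}\log(3/2)}=O(n^{-4}). \tag{9}$$

**The first exponent.** Integration by parts gives
$$\int_0^\infty e^{-s}I^{n-1}\,ds=(n-1)\int_0^\infty e^{-s}I^{n-2}\gamma\,ds .$$
Since $\gamma(s)\le1/s$, we get $\mathbb E[s\log(1+s)]\le\mathbb E[sI(s)]\le n-1$. By convexity, $\mathbb Es\le(1+o(1))n/\log n$.

In Lemma 2(a), restrict the integral to $s\ge\sqrt n$ and $z\le\log n$. Using (9) and Cauchy–Schwarz,
$$\lambda_1=\mathbb E\log\frac{s+z}{\max(s,z)}\ge(1-o(1))\,\mathbb E[1/s;\,s\ge\sqrt n]\ge(1-o(1))\frac{\log n}n. \tag{10}$$

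**Surviving vertices.** Fix $0<\delta<1/4$. Outside an event of probability $O(n^{-4})$, we have $s\ge\sqrt n$ and $z\le4\log n$. Given such $s$ and $z$, the number of coordinates smaller than $z$ is binomial, with success probability $I(z)/I(s)=o(1)$. So the insertion position satisfies $j\ge(1-\delta)n$ with probability $1-O_\delta(n^{-4})$.

Let $N=\lfloor(1-2\delta)n\rfloor$, and let $G$ be the event that this holds in all $N$ steps after time $k$. By stationarity, $\mathbb P(G^c)=O_\delta(n^{-3})$.

With $V_i^{(k)}=M_k(e_1+\dots+e_i)$, a step with insertion position $j$ gives $V_i^{(k+1)}=V_{i+1}^{(k)}$ for $i<j$. Hence, on $G$, at least $\delta n$ vertices from time $k$ are still vertices at time $k+N$.

By (1), the expected number of $i$ with $|P_i^{(k)}-\theta|\le\varepsilon\sigma_k$ is at most $2\varepsilon n$. Outside an event of probability $4\varepsilon/\delta$, this number is at most $\delta n/2$. If $G$ also holds, then
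$$\sum_i(P_i^{(k+N)}-\theta)^2\ge\frac{\delta n}2\,\varepsilon^2\sigma_k^2 .$$
Lemma 6 with $\rho=\delta n/2$ and Lemma 2(c) give
$$\lambda_1-\lambda_2\le\frac{\frac12\log n+O_\delta(1)}N .$$
By (10), $\limsup\eta\le1/(2-4\delta)$. Let $\delta\to0$. ∎

### 5.3. Proof of Theorem A(3)

Here we show that two distant vertices evolve essentially independently for about $n^2/\log n$ steps. Assume that $n$ is large.

**The stationary law.** The two dual branches are
$$q\mapsto(q_2,\dots,q_{n-1},q_1+q_n,q_1),\qquad q\mapsto(q_2,\dots,q_{n-1},q_1,q_1+q_n).$$
So we may take $\Omega^*=\mathbb R^n_{>0}$. On the section $x_1=1$, the density of $x$ is proportional to $1/(x_2\cdots x_n)$. Given $x$, the products $q_ix_i$ are independent standard exponentials.

The variable $u=-\log x_{n-1}$ has density proportional to
$$u^{n-3}\log\frac1{e^u-1}\qquad(0<u<\log2).$$
Hence $\mathbb P(u<\log\frac43)=O(e^{-cn})$. Given $u$, the variable $-\log x_2$ is the minimum of $n-3$ independent uniform points of $(0,u)$. Therefore
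$$\lambda_1=\mathbb Eu/(n-2)\ge c/n. \tag{11}$$
Since $x_n>1-x_{n-1}$, we also have
$$\mathbb P\Big(q_n>\sum_{i<n}q_i\Big)\le\mathbb P(x_n<\tfrac14)+(4/5)^{n-1}=O(e^{-cn}). \tag{12}$$

**The vertex process.** We use coordinates that extend Cassaigne's form of the two-dimensional algorithm (see [BST, §1]):
$$r=x_{n-1}-x_n,\qquad y_1=x_{n-1}+x_n-x_1,\qquad y_{i+1}=x_i-x_{i+1}\quad(1\le i\le n-2).$$
They identify $\Omega$ with the positive orthant, and $T$ with
$$(r;y_1,\dots,y_d)\mapsto(|r-y_1|;\ y_2,\dots,y_d,\min(r,y_1)).$$
Fix $k$, and let $R_0;W_1,\dots,W_d$ be the corresponding vertices at time $k$. The vertices at time $k+j$ are $R_j;W_{j+1},\dots,W_{j+d}$, where
$$W_{j+d}=R_{j-1}+W_j,\qquad R_j\in\{W_j,R_{j-1}\}.$$
Comparing two independent exponentials shows that, given $\mathcal F_{k+j-1}$, the choice $R_j=W_j$ has probability
$$p_j=\frac{q\cdot R_{j-1}}{q\cdot R_{j-1}+q\cdot W_j}.$$
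The vectors $R_{j-1}$ and $W_j$ are the images of $(1,\dots,1,0)$ and $(1,\dots,1)$ under $M_{k+j-1}$. So (12) and stationarity give $\mathbb P(p_j<1/3)=O(e^{-cn})$.

Using independent extra randomness, choose $U_j$ uniformly in $(0,p_j)$ if $R_j=W_j$, and uniformly in $(p_j,1)$ otherwise. The $U_j$ are then independent uniform variables, independent of $\mathcal F_k$. Moreover $R_j=W_j$ exactly when $U_j<p_j$.

**Locality.** Put $L=\lceil20\log n\rceil$, $m=\lfloor d/(3L)\rfloor$ and $N=md$. Let $G$ be the event that both of the following hold:

* $p_j\ge1/3$ for all $j\le N$;
* every $L$ consecutive indices in $[1,N]$ include one with $U_j<1/3$.

Then $\mathbb P(G^c)=O(n^{-6})$.

On $G$, for $L<j\le N$, the last $l\in[j-L,j-1]$ with $U_l<1/3$ satisfies $R_l=W_l$. Restarting the recursion there gives
$$W_{j+d}=\Phi(W_{j-L},\dots,W_j;\ U_{j-L},\dots,U_{j-1}),$$
where the function $\Phi$ depends only on $q$. If there is no such $l$, let $\Phi$ return $W_j$.

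On the whole probability space, use this recursion to define vectors $\widetilde W_{i+td}$ for $0\le t\le m$ and $tL<i\le d$, starting from $\widetilde W_i=W_i$. They agree with the true vertices on $G$. By induction, $\widetilde W_{i+td}$ depends only on $\mathcal F_k$ and the variables $U_{i'+t'd}$ with $i-tL\le i'\le i$ and $0\le t'<t$.

Since $mL\le d/3$, the variables
$$Y_1=\varphi(\widetilde W_{\lfloor d/2\rfloor+N}),\qquad Y_2=\varphi(\widetilde W_{d+N})$$
use disjoint sets of the $U_j$. They are thus independent given $\mathcal F_k$. On $G$, both occur among the $P_i^{(k+N)}$.

**Conclusion.** Condition on $\mathcal F_k$, and partition $\mathbb R$ into half-open intervals $J$ of length $\varepsilon^2\sigma_k$. Let $\nu_i(J)$ be the probability that $Y_i$ lies in $J$ or in one of its two neighbours. Then $\sum_J\nu_i(J)=3$. By (1) and Cauchy–Schwarz,
$$\mathbb P\Big(\max_{i=1,2}|Y_i-\theta|\le\varepsilon^2\sigma_k\Bigm|\mathcal F_k\Big)\le\sum_J\min\big(\varepsilon^2,\nu_1(J)\nu_2(J)\big)\le\varepsilon\sum_J\sqrt{\nu_1(J)\nu_2(J)}\le3\varepsilon .$$
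Lemma 6 applies with $\rho=1$. By Lemma 2(c),
$$\lambda_1-\lambda_2\le\frac{\log n+O(1)}N=O\Big(\frac{(\log n)^2}{n^2}\Big).$$
Together with (11), this completes the proof of Theorem A. ∎

## 6. Non-periodic triangle sequences

The proof of Theorem B applies the classical variation-diminishing principle, in its cyclic form, to Galois conjugates.

Associate to $x$ its gap vector $g=(x_1-x_2,\dots,x_{n-1}-x_n,x_n)$. If $g'$ is the gap vector after a step with digit $a$, then $g=\Gamma_ag'$, where
$$(g_2,\dots,g_n,g_1)=\big(g'_1,\dots,g'_{n-2},\ \ g'_{n-1}+g'_n,\ \ g'_n+a(g'_{n-1}+g'_n)\big). \tag{13}$$
Let $\operatorname{sc}(v)$ be the number of sign changes of $v$, read cyclically with zeros deleted. Adding a nonnegative multiple of an entry to a neighbouring entry cannot increase $\operatorname{sc}$. Indeed, the operation inserts the sum between the two entries and then deletes one of them. Formula (13) consists of two such operations and a rotation, so
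$$\operatorname{sc}(\Gamma_av)\le\operatorname{sc}(v)\qquad(v\in\mathbb R^n). \tag{14}$$

**Proposition 7.** Let $x\in\Omega$ be a $\mathbb Q$-basis of a totally real field $K$, with gap vector $g$. Suppose that $\operatorname{sc}(\tau g)\ge4$ for every embedding $\tau\ne\mathrm{id}$. Then the triangle sequence of $x$ is infinite and not eventually periodic.

*Proof.* Each step preserves linear independence over $\mathbb Q$, so the algorithm never terminates. By (14), the hypothesis passes from $x$ to $Tx$. It therefore suffices to exclude a purely periodic sequence.

Let $\Pi$ be the product of the $\Gamma_a$ over a period. We have $\Gamma_a\ge\Gamma_0$ entrywise, and the graph of $\Gamma_0$ is an $n$-cycle with a loop. So $\Pi$ is primitive. Since $g\in\Pi^m\mathbb R^n_{>0}$ for all $m$, the vector $g$ is a Perron eigenvector: $\Pi g=\beta g$ with $\beta\in K$.

The eigenvalue $\beta^2$ of $\Pi^2$ is simple, so the ratios $g_i/g_1$ lie in $\mathbb Q(\beta^2)$. These ratios span $K$, whence $\mathbb Q(\beta^2)=K$. Thus $\Pi^2$ has $n$ distinct positive eigenvalues $\tau(\beta)^2$, with eigenvectors $\tau g$.

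The vectors $\tau g$ with $\tau\ne\mathrm{id}$ span a hyperplane. It contains a nonzero vector $v$ supported on the first two coordinates. By (14), $\operatorname{sc}(\Pi^{2m}v)\le2$ for all $m$.

On the other hand, $\Pi^{2m}v/|\Pi^{2m}v|$ converges to a nonzero multiple of some $\tau g$ with $\tau\ne\mathrm{id}$. This limit has no zero entry and has at least four cyclic sign changes, a contradiction. ∎

**Proof of Theorem B.** Under its real embeddings, $K$ is dense in $\mathbb R^n$. We may therefore choose $g\in K^n$ as close as we like to any given positive vector, with $(\tau g_1,\dots,\tau g_4)$ of signs $(+,-,+,-)$ for all $\tau\ne\mathrm{id}$. We may also require $\det(\tau g_i)\ne0$, an open dense condition, so that $g$ is a basis. Proposition 7 applies to the vector $x$ with these gaps.

For the example, $\xi=\sqrt2+\sqrt3-1$ exceeds $1$, and its other three conjugates are negative. The gap vector is $(\xi^2(\xi-1),\ \xi(\xi-1),\ \xi-1,\ 1)$. Each of its three other conjugates has signs $(-,+,-,+)$, so Proposition 7 applies. ∎
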